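\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\vn{\vec{n}}
\newcommand\eps{\varepsilon}
\newcommand\supp{\operatorname{supp}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\begin{document}
\title{Balanced configurations and embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Traizet constructs minimal surfaces of finite total curvature in $\R^3$ from non-degenerate solutions of a system of balance equations. We determine all the types of neck configurations for which the hypotheses of his construction can be met. For generic neck sizes we show that the solutions are finite in number, and we count them.

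As an application, for each $r\geq 4$ there are exponentially many (in the genus) pairwise non-congruent complete embedded minimal surfaces of finite total curvature with $r$ ends, all having the same genus and the same logarithmic growths. For $r\geq 5$ the base of the exponential is at least $4\cos^2(\pi/(r-1))$.
\end{abstract}
\maketitle

\section{Introduction}
Let $r\geq 3$ be an integer and put $L=r-1$. A configuration of necks between $r$ horizontal planes is specified by three things:
\begin{enumerate}
\item[(a)] A \emph{type} $\vn=(n_1,\dots,n_L)$ of positive integers. There are $n_k$ necks at level $k$, that is, between the planes $k$ and $k+1$. Let $I$ be the set of all necks, and $N=|I|$. Two distinct necks are \emph{adjacent} if their levels differ by at most one.
\item[(b)] \emph{Neck sizes} $c=(c_1,\dots,c_L)$. In geometry these are positive, but we allow complex values. An adjacent pair $u,v$ has weight $a_{uv}=2c_k^2$ if both necks are at level $k$, and $a_{uv}=-c_kc_{k+1}$ if they are at levels $k$ and $k+1$.
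\item[(c)] \emph{Positions} $p=(p_u)\in\C^I$, with $p_u\neq p_v$ whenever $u$ and $v$ are adjacent.
\end{enumerate}
The potential, and the force on the neck $u$, are
\begin{equation}\label{force}
\Phi=\sum_{\{u,v\}\text{ adjacent}}a_{uv}\log(p_u-p_v),\qquad
F_u=\frac{\partial\Phi}{\partial p_u}=\sum_{v\text{ adjacent to }u}\frac{a_{uv}}{p_u-p_v}.
\end{equation}
The forces satisfy two identities:
\begin{equation}\label{virial}
\sum_uF_u=0,\qquad \sum_up_uF_u=W(c):=\sum_{k=1}^Ln_k(n_k-1)c_k^2-\sum_{k=1}^{L-1}n_kn_{k+1}c_kc_{k+1}.
\end{equation}

\begin{definition}
A configuration is balanced if all $F_u$ vanish. A balanced configuration is non-degenerate if the matrix $(\partial F_u/\partial p_v)$ has rank $N-2$.
\end{definition}
The rank cannot be larger, because the maps $z\mapsto\alpha z+\beta$ preserve balance. Balance forces $W(c)=0$, and we put
$$\mathcal{C}(\vn)=\{c\in\R_{>0}^L\mid W(c)=0,\ dW(c)\neq0\}.$$

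\subsection{From configurations to surfaces}
Set $Q_k(c)=n_{k-1}c_{k-1}-n_kc_k$ for $1\leq k\leq r$, with $n_0=n_r=0$. An embedded horizontal end has \emph{logarithmic growth} $Q$ if it is the graph of a function $Q\log|z|+O(1)$. The following is the main theorem of \cite{T1}.

\begin{theorem}[Traizet]\label{gluing}
Suppose we are given a non-degenerate balanced configuration with neck sizes $c^0\in\mathcal{C}(\vn)$, and let $p(c)$ be its continuation to nearby $c\in\mathcal{C}(\vn)$. For such $c$ and small $t>0$ there are complete minimal surfaces $M(t,c)$ in $\R^3$ of finite total curvature, of genus $N-L$ and with $r$ embedded horizontal ends, such that:
\begin{enumerate}
\item $M(t,c)$ consists of $r$ graphs over horizontal domains, the $k$-th being joined to the next by $n_k$ necks. As $t\to0$, each neck converges after translation to a vertical catenoid, and the horizontal positions of the necks converge after a common rescaling to $p(c)$.
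\item The logarithmic growth of the $k$-th end tends to $Q_k(c)$ as $t\to 0$.
\item If $Q_1(c^0)<\dots<Q_r(c^0)$, then $M(t,c)$ is embedded.
\end{enumerate}
The surfaces and their growths depend continuously on $(t,c)$, and the limits are uniform in $c$.
\end{theorem}

\begin{remark}
The last sentence is taken from the proof in \cite{T1}, which applies the implicit function theorem to equations having the growths among their variables (see also the outline of the method in \cite[Section 4]{CDKM}). We need it only in Section \ref{equal}, to make the growths of different surfaces exactly equal rather than arbitrarily close.
\end{remark}

\subsection{The existence problem}
Theorem \ref{gluing} leaves an algebraic problem: for which types can its hypotheses be met, and in how many ways? The same equations also constrain the degenerations of embedded minimal surfaces \cite{T2}, so the problem concerns the boundary of their moduli space.

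For $r=3$ the set $\mathcal{C}(\vn)$ is empty unless $\vn$ is $(1,m)$ or $(m,1)$ with $m\geq2$. These types give the Costa--Hoffman--Meeks families \cite{HM,T1}. For $r\geq4$, solutions have been found for special types. There are dihedral configurations of type $(1,m,\dots,m)$, configurations obtained by perturbing singular ones, and numerical examples \cite{T1,T3}; see \cite[Section 3]{CDKM} for a summary. The types $(3,2,m)$ are used in \cite{Ind}. As far as we know, the problem has remained open for general types. Our first result solves it.

\begin{theorem}\label{existence}
Let $r\geq4$. There is a non-degenerate balanced configuration of type $\vn$ with neck sizes in $\mathcal{C}(\vn)$ if and only if
\begin{enumerate}
\item[(i)] $n_k\geq2$ for $1<k<L$,
\item[(ii)] the real quadratic form $W$ is indefinite, and
\item[(iii)] $\vn$ is not $(1,m,1)$ with $m\geq3$.
\end{enumerate}
In this case such a configuration exists for all $c$ in a dense open subset of $\mathcal{C}(\vn)$.
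\end{theorem}

The construction of maxfaces in Lorentz space in \cite{CDKM} has the same balance and non-degeneracy conditions, so these configurations can be used there as well.

\subsection{The number of balanced configurations}
Call a type with $r\geq 4$ \emph{admissible} if it satisfies (i) and (ii) and is not of the form $(1,m,1)$. We will see that the complex quadric $Z(\vn)=\{W=0\}\subset\C^L$ is then irreducible. The word ``generic'' refers to a non-empty Zariski open subset of $Z(\vn)$.

\begin{theorem}\label{count}
Let $\vn$ be admissible and $c\in Z(\vn)$ generic.
\begin{enumerate}
\item[(a)] Up to the maps $z\mapsto\alpha z+\beta$ there are finitely many balanced configurations, the necks being labelled. Counted with multiplicity, their number is
\begin{equation}\label{nu}
\nu(\vn)=\frac{\prod_{k=1}^{L-1}(n_k+n_{k+1}-2)!}{\prod_{k=2}^{L-1}(n_k-2)!}.
\end{equation}
\item[(b)] If $n_j=2$ for some $1<j<L$, then all of them are non-degenerate.
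\end{enumerate}
\end{theorem}

\subsection{Applications to minimal surfaces}
Consider complete embedded minimal surfaces of finite total curvature, with genus $g$ and $r$ ends, up to congruence. Near a non-degenerate surface they depend on $r-1$ parameters \cite{PR}. This is also the number of independent logarithmic growths, so it is natural to count the surfaces with given growths. Let $\mathcal{N}(g,r)$ be the supremum, over $Q\in\R^r$, of the number of congruence classes of such surfaces with growths $Q$.

The constructions of Kapouleas \cite{Kap} and Traizet \cite{T1} give embedded examples with arbitrarily many ends. We do not know of an earlier exponential lower bound for $\mathcal{N}(g,r)$, for any $r$.

\begin{theorem}\label{many}
Put $\rho_4=2^{1/15000}$, and $\rho_r=4\cos^2\frac{\pi}{r-1}$ for $r\geq5$. For each $r\geq4$ there is a constant $A$ such that, for all sufficiently large $g$,
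$$\mathcal{N}(g,r)\geq g^{-A}\rho_r^{\,g}.$$
\end{theorem}

Thus $\rho_5=2$, and $\rho_r\to4$ as $r\to\infty$. We have not tried to optimize $\rho_4$. We do not claim that these surfaces lie in different components of the moduli space.

\subsection{Complex neck sizes}
The function $e^\Phi$ is a master function, of the kind attached to weighted hyperplane arrangements by Schechtman and Varchenko \cite{SV}. Its weights lie on a quadric of dimension $L-1$, so the theorems for generic weights in \cite{Var,OT} do not apply. The proofs go as follows.
\begin{itemize}
\item Since $Z(\vn)$ is irreducible, it is enough to find non-degenerate solutions at one of its points. That point need not be real.
\item We start with three levels, make the middle one very small, and make $c_1/c_3$ nearly imaginary. The small necks then tie together two sets of Fekete points, whose outward forces cancel.
\item Further levels are added one at a time, each much smaller than the last. The new necks collect at the critical points of the polynomial whose roots form the previous level. They can be distributed among these points in many ways.
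\item The total number of solutions is an Euler characteristic. In the situation of Theorem \ref{count}(b), the solutions we construct exhaust it.
\end{itemize}
The Euler characteristic formula is due to Varchenko, Orlik--Terao and Silvotti \cite{Var,OT,Sil}. Finding critical points of master functions in a limit with several scales is an idea of Reshetikhin and Varchenko \cite{RV}, and Traizet \cite{T1} perturbs singular configurations of necks. Our local models are Stieltjes' electrostatic equilibria \cite[Section 6.7]{Sz}. Stieltjes polynomials also appear in the singly periodic problem treated in \cite{CCL}.

\section{The arrangement attached to a type}

\subsection{Slices}\label{slices}
Let $U$ be the space of positions modulo the maps $z\mapsto\alpha z+\beta$. Placing two adjacent necks at $0$ and $1$ identifies $U$ with the complement of a hyperplane arrangement in $\C^{N-2}$. If $W(c)=0$, the form $d\Phi$ descends to $U$ by \eqref{virial}, and its zeros are the balanced configurations.

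Locally we may \emph{pin} any two necks with distinct positions. When $W(c)=0$, the forces on them vanish as soon as the other $N-2$ forces do, again by \eqref{virial}. A non-degenerate balanced configuration is then a simple zero of these $N-2$ forces, viewed as functions of the $N-2$ unpinned positions.

The group $\mathfrak{S}=\prod_kS_{n_k}$ acts on $U$ by relabelling the necks, and preserves $d\Phi$. Reversing the order of the levels also preserves the equations.

\subsection{The quadric of neck sizes}
Put $A_k=n_kc_k$, $A_0=A_r=0$ and $e_k=1-1/n_k$. Then
\begin{equation}\label{dirichlet}
W=\sum_{k=1}^Le_kA_k^2-\sum_{k=1}^{L-1}A_kA_{k+1}
=\frac12\sum_{k=1}^{r}(A_k-A_{k-1})^2-\sum_{k=1}^L\frac{A_k^2}{n_k}.
\end{equation}

\begin{lemma}\label{quadric}
If $\vn$ is admissible, then $W$ is irreducible over $\C$, and $\mathcal{C}(\vn)$ is not empty. Every non-empty Zariski open subset of $Z(\vn)$ meets $\mathcal{C}(\vn)$ in a dense open set.
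\end{lemma}
\begin{proof}
The matrix of $W$ is tridiagonal with non-zero entries next to the diagonal, so its rank is at least $L-1$. A quadratic form of rank at least three is irreducible. This settles $L\geq 4$. For $L=3$ the determinant, in the variables $A_k$, is $e_1e_2e_3-(e_1+e_3)/4$, and $(e_1,e_3)\neq(0,0)$. If the determinant vanished, we would have $e_1,e_3>0$ and
$$W=e_1\Bigl(A_1-\frac{A_2}{2e_1}\Bigr)^2+e_3\Bigl(A_3-\frac{A_2}{2e_3}\Bigr)^2,$$
contrary to (ii).

Replacing each real $c_k$ by $|c_k|$ does not increase $W$. So by (ii), $W$ is negative at some point of $\R^L_{>0}$. It is positive near $(0,1,0,\dots,0)$, since $n_2\geq2$. On a segment in $\R^L_{>0}$ joining two such points, $W$ has degree at most two and changes sign. It therefore has a simple zero, which lies in $\mathcal{C}(\vn)$.

Finally, $\mathcal{C}(\vn)$ is open in the set of smooth real points of the irreducible variety $Z(\vn)$. Hence each of its non-empty open subsets is Zariski dense in $Z(\vn)$.
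\end{proof}

\begin{lemma}\label{spread}
Let $\vn$ be admissible. Suppose that for one $c\in Z(\vn)$ the form $d\Phi$ has at least $K$ simple zeros in $U$. Then the same holds for generic $c$. This remains true if we count $\mathfrak{S}$-orbits of simple zeros.
\end{lemma}
\begin{proof}
In both cases the set of $c\in Z(\vn)$ with the stated property is constructible. It is open in the classical topology, by the implicit function theorem. A non-empty subset of an irreducible variety with these two properties contains a non-empty Zariski open set.
\end{proof}

\subsection{Proof of Theorem \ref{count}(a)}
For $S\subseteq I$, let $a_S(c)$ be the sum of the weights of the adjacent pairs in $S$.

\begin{lemma}\label{nonresonant}
Let $\vn$ be admissible, and let $S\subsetneq I$ contain an adjacent pair. Then $a_S$ does not vanish identically on $Z(\vn)$.
\end{lemma}
\begin{proof}
Let $m_k$ be the number of necks of $S$ at level $k$. Then $a_S$ is given by the formula for $W$ with $m_k$ in place of $n_k$, and is a non-zero polynomial. If it vanishes on $Z(\vn)$, then $a_S=tW$ with $t\neq0$. Put $\theta_k=m_k/n_k\leq1$. Comparing coefficients gives $\theta_k\theta_{k+1}=t>0$ for all $k<L$. When $n_k\geq2$ it also gives
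$$t=\theta_k\,\frac{m_k-1}{n_k-1}\leq\theta_k^2,$$
with equality only if $\theta_k=1$. An admissible type has two consecutive levels $k,k+1$ with at least two necks each. Since $t^2=\theta_k^2\theta_{k+1}^2$, equality holds for both. So $t=1$, every $\theta_j$ equals $1$, and $S=I$, a contradiction.
\end{proof}

View $U$ as the complement of an arrangement in $\mathbb{P}^{N-2}$. Let $P$ be its De Concini--Procesi compactification for the irreducible flats \cite{DP}. It is smooth and projective, and $E=P-U$ has normal crossings. Each component of $E$ lies over a locus where the necks of some set $S$ as in Lemma \ref{nonresonant} coincide. The residue of $d\Phi$ along that component is $a_S$.

For generic $c$ all these residues are non-zero. So $d\Phi$, as a section of $\Omega^1_P(\log E)$, has no zero on $E$. Its zero scheme is complete and lies in the affine variety $U$, and hence is finite. Its length is the degree of the top Chern class of $\Omega_P^1(\log E)$, which is $(-1)^{N-2}\chi(U)$ (compare \cite{Sil}).

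To compute $\chi(U)$, pin the first two necks and add the others one at a time, in order of level. The earlier necks adjacent to a new one are adjacent to each other, so their positions are distinct. Thus $U$ is an iterated fibre bundle with punctured planes as fibres. A fibre with $j$ punctures contributes a factor $j-1$ to $(-1)^{N-2}\chi(U)$. The first two levels contribute $(n_1+n_2-2)!$. For $k\geq2$, level $k+1$ contributes
$$\prod_{i=1}^{n_{k+1}}(n_k+i-2)=\frac{(n_k+n_{k+1}-2)!}{(n_k-2)!}.$$
The product is $\nu(\vn)$. \qed

\section{Levels of small necks}\label{small}
In this section $\delta$ is a small parameter and $\eps=\delta^2$. We write $F(x)$ for the force on the neck whose position is called $x$.

The three constructions below follow one pattern. We choose neck sizes depending on $\eps$ with $W=0$, pin two necks, and make a change of variables that is locally invertible for $\delta\neq0$. After multiplication by non-zero factors, the remaining forces extend holomorphically to $\delta=0$. We exhibit a simple zero of the system at $\delta=0$. The implicit function theorem and Section \ref{slices} then give a non-degenerate balanced configuration for every small $\delta\neq0$.

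\subsection{Two classical equilibria}\label{classical}
Let $h_1>\dots>h_\mu$ be the zeros of the Hermite polynomial of degree $\mu$. Its differential equation and its three term recurrence give
\begin{equation}\label{hermite}
\sum_{j\neq i}\frac1{h_i-h_j}=h_i,\qquad |h_i|\leq\sqrt{2\mu}.
\end{equation}
For $\kappa\in\C^*$, the system
\begin{equation}\label{cluster}
\sum_{j\neq i}\frac2{w_i-w_j}-\kappa w_i=0,\qquad 1\leq i\leq\mu,
\end{equation}
therefore has the $\mu!$ solutions obtained by permuting the collinear points $\sqrt{2/\kappa}\,h_i$. They are simple, because the Jacobian is $-\kappa$ times the matrix of the positive definite form $\sum v_i^2+\sum_{i<j}(v_i-v_j)^2/(h_i-h_j)^2$.

Next let $m\geq2$, $y_1=-1$ and $y_2=1$. On the region $-1<y_3<\dots<y_m<1$, the function $\sum_{i<j}\log|y_i-y_j|$ has negative definite Hessian and tends to $-\infty$ at the boundary. Its maximum is a simple solution of
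\begin{equation}\label{fekete}
\sum_{j\neq i}\frac1{y_i-y_j}=0,\qquad 3\leq i\leq m.
\end{equation}
The points $y_1,\dots,y_m$ are the \emph{Fekete points} of $[-1,1]$.

\subsection{Adding a level}
\begin{lemma}\label{adding}
Let $p$ be a non-degenerate balanced configuration of type $(n_1,\dots,n_L)$, with $n_L\geq2$, $c\in(\C^*)^L$ and $dW(c)\neq0$. Let $R$ be the monic polynomial whose roots form level $L$, and assume that the zeros $\xi_\alpha$ of $R'$ are simple.

For any $m\geq1$ and small $\delta\neq 0$, there are $(n_L+m-2)!/(n_L-2)!$ distinct non-degenerate balanced configurations of type $(n_1,\dots,n_L,m)$ whose first $L$ levels tend to $p$. Their neck sizes are non-zero, satisfy $dW\neq0$, and depend only on $c$, $m$ and $\delta$. The new necks form clusters $\xi_\alpha(\delta)+\delta w_i(\delta)$, where $\xi_\alpha(\delta)\to\xi_\alpha$ and the $w_i(\delta)$ in each cluster tend to distinct collinear points.
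\end{lemma}
\begin{proof}
The quadratic form of the new type restricts to $W$ on $c_{L+1}=0$. Since $dW(c)\neq0$, it has zeros $(c(\eps),\eps)$ with $c(\eps)$ holomorphic and $c(0)=c$. Its differential at these points is non-zero for small $\eps$.

Pin two old necks. The zeros $\xi_\alpha$ are holomorphic functions of the old positions. Assign each new neck $i$ to one of them, and write its position as $x_i=\xi_\alpha+\delta w_i$. The forces on the old necks change by $O(\eps)$. For the new ones,
$$\delta^{-3}F(x_i)=\sum_{j\neq i}\frac{2\delta}{x_i-x_j}-\frac{c_L(\eps)}{\delta}\frac{R'(x_i)}{R(x_i)}.$$
At $\delta=0$ this is the left side of \eqref{cluster} for the cluster of $i$, with $\kappa=c_LR''(\xi_\alpha)/R(\xi_\alpha)\neq0$. The Jacobian at $\delta=0$ is block triangular with invertible diagonal blocks.

We get one solution for each way of distributing $m$ labelled necks into $n_L-1$ ordered lists, possibly empty. There are $(n_L+m-2)!/(n_L-2)!$ such ways.
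\end{proof}

\subsection{A small middle level}
\begin{lemma}\label{middle}
Let $a,b,m\geq2$. For small $\delta\neq0$ there is a non-degenerate balanced configuration of type $(a,b,m)$, with non-zero neck sizes and $dW\neq0$, whose first and third levels tend to sets of Fekete points.
\end{lemma}
\begin{proof}
Take neck sizes $(\gamma,\eps,1)$, where $\gamma=\gamma(\eps)$ is a root of
$$W=a(a-1)\gamma^2+m(m-1)-b\eps(a\gamma+m)+b(b-1)\eps^2.$$
At $\eps=0$ the roots are simple, non-zero and purely imaginary. So $\gamma$ is holomorphic in $\eps$, $\gamma\neq0,-1$, and $dW\neq0$.

Call the positions at the three levels $x_i$, $s_i$ and $y_i$. Pin $y_1=-1$ and $y_2=1$. Divide the middle level into two clusters, of sizes $\mu_1,\mu_2\geq1$. For $\alpha=1,2$ and $i$ in cluster $\alpha$, put
$$x_\alpha=y_\alpha+\eps q_\alpha,\qquad s_i=y_\alpha+\eps q_\alpha\zeta_i,\qquad\zeta_i=\frac1{1+\gamma}+\delta w_i.$$
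The variables are now $x_3,\dots,x_a$, $y_3,\dots,y_m$, $q_1,q_2\in\C^*$ and the $w_i$.

At $\delta=0$, the equations $F(x_i)=0$ and $F(y_i)=0$ for $i\geq3$ are two copies of \eqref{fekete}. We solve them by Fekete points. For $\alpha=1,2$, at $\delta=0$,
$$F(x_\alpha)=2\gamma^2\sum_{j\neq\alpha}\frac1{x_\alpha-x_j}-\frac{(1+\gamma)\mu_\alpha}{q_\alpha}.$$
The sum is non-zero, since $x_\alpha$ is an end point of $[-1,1]$. So there is a simple zero $q_\alpha\in\C^*$. Finally, with $j$ running over the cluster of $i$,
$$q_\alpha F(s_i)=\sum_{j\neq i}\frac{2\delta}{w_i-w_j}-\Bigl(\frac1{\zeta_i}+\frac{\gamma}{\zeta_i-1}\Bigr)+O(\delta^2).$$
The function $1/\zeta+\gamma/(\zeta-1)$ vanishes at $\zeta=1/(1+\gamma)$, with derivative $-(1+\gamma)^3/\gamma$. Hence $q_\alpha F(s_i)/\delta$ extends to $\delta=0$, and gives \eqref{cluster} there with $\kappa=-(1+\gamma)^3/\gamma\neq 0$.

In the order in which we solved the equations, the Jacobian is block triangular with invertible diagonal blocks.
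\end{proof}

\subsection{A single neck at the first level}
Let $b,m\geq2$, and let $\mu_1,\dots,\mu_m$ be non-negative integers with sum $b$. Put
\begin{equation}\label{psi}
\lambda_i=\frac{m(m-1)\mu_i}{b},\qquad\Psi(y)=2\sum_{i<j}\log(y_i-y_j)-\sum_{\mu_i>0}\lambda_i\log y_i.
\end{equation}
Here the $y_i$ are distinct, and $y_i\neq0$ if $\mu_i>0$. The function $\Psi$ is invariant under scaling. So at a critical point $y$, the vector $y$ lies in the kernel of the Hessian.

\begin{lemma}\label{single}
Let $y$ be a critical point of $\Psi$ at which the Hessian has rank $m-1$. For small $\delta\neq0$ there is a non-degenerate balanced configuration of type $(1,b,m)$ whose first level is $0$, whose third level tends to $y$, and whose second level has $\mu_i$ necks tending to $y_i$ for each $i$. Its neck sizes are non-zero, satisfy $dW\neq0$, and depend only on $b$, $m$ and $\delta$.
\end{lemma}
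\begin{proof}
Take neck sizes $(\gamma/\eps,\eps,1)$, with $\gamma=m(m-1)/b-m\eps+(b-1)\eps^2$. Then $W=0$ and $\partial W/\partial c_1=-b\eps\neq0$. Pin the first neck at $0$, and pin one non-zero $y_i$. Divide the second level into clusters of sizes $\mu_\alpha$, and for $i$ in cluster $\alpha$ put
$$s_i=y_\alpha(1+\eps\zeta_i),\qquad\zeta_i=-\frac1\gamma+\delta w_i.$$
The cluster $\alpha$ exerts the force $\sum_i 1/(y_\alpha\zeta_i)$ on $y_\alpha$. It follows that $F(y_\alpha)=\partial\Psi/\partial y_\alpha$ at $\delta=0$, for every $\alpha$. Also, with $j$ running over the cluster of $i$,
$$y_\alpha F(s_i)=\sum_{j\neq i}\frac{2\delta}{w_i-w_j}-\gamma-\frac1{\zeta_i}+O(\delta^2).$$
So $y_\alpha F(s_i)/\delta$ gives \eqref{cluster} at $\delta=0$, with $\kappa=-\gamma^2$. Once more the Jacobian is block triangular with invertible diagonal blocks.
\end{proof}

\begin{corollary}\label{base}
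Let $b,m\geq2$. For small $\delta\neq0$ there is a non-degenerate balanced configuration of type $(1,b,m)$, with non-zero neck sizes and $dW\neq0$, whose third level tends to a set of Fekete points.
\end{corollary}
\begin{proof}
Take $\mu_1,\mu_2>0$ and all other $\mu_i=0$. Use the affine coordinate in which $y_1=-1$ and $y_2=1$, so that the origin becomes a variable point $x$. Up to a constant,
$$\Psi=2\sum_{i<j}\log(y_i-y_j)-\lambda_1\log(x+1)-\lambda_2\log(x-1).$$
The variables separate. The Fekete points and $x=(\lambda_1-\lambda_2)/(\lambda_1+\lambda_2)$ give a non-degenerate critical point, and Lemma \ref{single} applies.
\end{proof}

\subsection{Regular sets}
To apply Lemma \ref{adding} repeatedly, we must know that the polynomial of each new level has simple critical points. Fix an integer $N$; it will be the total number of necks.

A \emph{weighting} of a finite set $X\subset\C$ is a function $\mu:X\to\Z_{\geq0}$ with $1\leq\sum\mu(x)\leq N$. The function
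$$f_{X,\mu}(z)=\sum_{x\in X}\frac{\mu(x)}{z-x}$$
has $|\supp\mu|-1$ zeros in $\C$, counted with multiplicity, and none lies in $\supp\mu$. Let $X^\mu$ be the union of $\supp\mu$ and the set of these zeros.

\begin{definition}
Every finite set is $0$-regular. For $d\geq1$, the set $X$ is $d$-regular if, for every weighting $\mu$, the zeros of $f_{X,\mu}$ are simple and $X^\mu$ is $(d-1)$-regular.
\end{definition}

\begin{lemma}\label{regular}
\begin{enumerate}
\item[(a)] Subsets and small perturbations of a $d$-regular set are $d$-regular.
\item[(b)] A collinear set is $d$-regular for all $d$.
\item[(c)] Let $Y$ and $Y_y$, for $y\in Y$, be $d$-regular. Suppose that $y(\delta)\to y$ and $Y_y(\delta)\to Y_y$, point by point, as $\delta\to0$. Then $X=\bigcup_y\bigl(y(\delta)+\delta Y_y(\delta)\bigr)$ is $d$-regular for small $\delta\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $d$. A weighting of a subset extends by zero. There are finitely many weightings, and simple zeros move continuously. This gives (a). For a collinear set, $f_{X,\mu}$ has a zero between any two consecutive poles. These account for all its zeros, which gives (b).

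For (c), fix a weighting $\mu$ of $X$. Let $\mu_y$ be its restriction to the cluster at $y$, and $\bar\mu(y)$ the total weight of that cluster. Away from $\supp\bar\mu$, the function $f_{X,\mu}$ tends to $f_{Y,\bar\mu}$. For $y\in\supp\bar\mu$, the function $\delta f_{X,\mu}(y(\delta)+\delta w)$ tends to $f_{Y_y,\mu_y}(w)$. The limits have simple zeros, and these produce
$$(|\supp\bar\mu|-1)+\sum_{y\in\supp\bar\mu}(|\supp\mu_y|-1)=|\supp\mu|-1$$
distinct zeros of $f_{X,\mu}$. So all its zeros are simple. Moreover $X^\mu$ is again a union of clusters. The centres tend to $Y^{\bar\mu}$, the rescaled cluster at $y\in\supp\bar\mu$ tends to $Y_y^{\mu_y}$, and the other clusters are single points. By induction $X^\mu$ is $(d-1)$-regular.
\end{proof}

\begin{corollary}\label{iterate}
In Lemma \ref{adding}, suppose that $n_L\leq N$ and that level $L$ is $d$-regular with $d\geq1$. Then the hypothesis on $R'$ holds. For small $\delta$, the new level of each configuration obtained is $(d-1)$-regular.
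\end{corollary}
\begin{proof}
Take $\mu=1$, so that $f_{X,\mu}=R'/R$. The zeros of $R'$ are then simple, and any set of them is $(d-1)$-regular. Now use Lemma \ref{regular}(b) and (c).
\end{proof}

\section{Proofs of Theorems \ref{existence} and \ref{count}}

\subsection{Necessity of (i) and (ii)}
If $\mathcal{C}(\vn)$ is not empty, then $W$ takes both signs, which is (ii).

Suppose that $n_k=1$ with $1<k<L$, and take a balanced configuration with this neck at $0$. Write $\Phi=\Phi_-+\Phi_+$, where $\Phi_+$ involves the levels $\geq k$ and $\Phi_-$ the levels $\leq k$. The derivatives of $\Phi_+$ at the levels $>k$ vanish. By translation invariance, so does its derivative at level $k$. Therefore scaling the levels $>k$ about $0$, and leaving the others fixed, preserves balance. So the configuration is degenerate.

\subsection{The types $(1,m,1)$}
Let $m\geq2$, and normalize $c_2=1$. Then $W=0$ says that $c_1+c_3=m-1$. Let $x$ and $y$ be the positions at levels $1$ and $3$, and $R$ the monic polynomial of level $2$.

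If $m=2$, pin the roots of $R$ at $\pm1$. Up to a constant, $\Phi=-c_1\log(x^2-1)-c_3\log(y^2-1)$. So $x=y=0$ is a non-degenerate solution for every $c\in\mathcal{C}(\vn)$.

Let $m\geq3$, and suppose there is a non-degenerate solution. By the implicit function theorem we may assume that $c_1\notin\Z$. The equations at level $2$ say that
$$(z-x)(z-y)R''-\bigl(c_1(z-y)+c_3(z-x)\bigr)R'$$
vanishes at the $m$ roots of $R$. Its degree is less than $m$, because $c_1+c_3=m-1$. So it is zero, and $R''/R'=c_1/(z-x)+c_3/(z-y)$. The residues of $R''/R'$ are integers, so $x=y$. We may then take $x=y=0$ and $R=z^m-1$.

Now move $x$ and $y$ with velocities $c_3$ and $-c_1$, keeping $R$ fixed. The forces at level $2$ do not change to first order. Neither do those at levels $1$ and $3$, since $R'/R$ vanishes to order $m-1\geq2$ at $0$. This contradicts non-degeneracy.

\subsection{Admissible types}
Let $\vn$ be admissible. Reversing the levels if necessary, we may assume that $n_3\geq2$. Apply Lemma \ref{middle} if $n_1\geq2$, and Corollary \ref{base} if $n_1=1$. This gives a non-degenerate balanced configuration of type $(n_1,n_2,n_3)$. For small $\delta$ its third level is $L$-regular, by Lemma \ref{regular}(a) and (b).

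Add the levels $4,\dots,L$ in turn, using Lemma \ref{adding} and Corollary \ref{iterate}, with a new small parameter at each step. Condition (i) ensures that the level being built upon has at least two necks. We obtain a non-degenerate balanced configuration of type $\vn$ for some $c\in Z(\vn)$. Lemmas \ref{spread} and \ref{quadric} now complete the proof of Theorem \ref{existence}. \qed

\subsection{Proof of Theorem \ref{count}(b)}
Start instead with the type $(n_{j-1},2,n_{j+1})$, which is not $(1,2,1)$. Lemma \ref{middle} or Corollary \ref{base}, reversed if necessary, gives a non-degenerate balanced configuration of this type whose two outer levels are $L$-regular. Relabelling those levels gives $n_{j-1}!\,n_{j+1}!$ configurations. They are distinct modulo affine maps, since an affine map fixing both middle necks is the identity.

Add the levels above, and then those below, keeping all the configurations provided by Lemma \ref{adding}. At each step there are finitely many of them, with common neck sizes, so one small parameter serves for all. The regularity of the level at the opposite end is preserved, by Lemma \ref{regular}(a). For some $c\in Z(\vn)$ we obtain
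$$n_{j-1}!\,n_{j+1}!\prod_{k=j+1}^{L-1}\frac{(n_k+n_{k+1}-2)!}{(n_k-2)!}\ \prod_{k=2}^{j-1}\frac{(n_k+n_{k-1}-2)!}{(n_k-2)!}=\nu(\vn)$$
simple zeros of $d\Phi$. By Lemma \ref{spread} there are at least as many for generic $c$. By part (a) there are no other zeros. \qed

\section{Configurations with four ends}\label{four}
For $r=4$, the solutions in Theorem \ref{count}(b) form a single $\mathfrak{S}$-orbit. To get many orbits we use Lemma \ref{single}.

\begin{proposition}\label{fourends}
Let $B\geq2$ be even and $m\geq10^4B$. For some $c\in Z(1,3B,m)$, the form $d\Phi$ has at least $\binom{B}{B/2}$ $\mathfrak{S}$-orbits of simple zeros.
\end{proposition}

Put $m'=\lfloor m/2\rfloor$ and $\tau=B/m\leq10^{-4}$. Index the third level by $\pm1,\dots,\pm m'$, together with $0$ if $m$ is odd. Choose $\mu_1,\dots,\mu_B\in\{1,2\}$, with each value taken $B/2$ times. Put $\mu_{-i}=\mu_i$, and let all other $\mu_i$ be zero. Then $b=3B$. In \eqref{psi}, the non-zero $\lambda_i$ are equal to $\lambda$ or $2\lambda$, where
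\begin{equation}\label{lambda}
\lambda=\frac{m(m-1)}{3B}\geq\frac{m}{4\tau}.
\end{equation}
We work at real points, and replace $\Psi$ by its real part.

\subsection{A symmetric critical point}\label{symmetric}
Restrict $\Psi$ to the points with $y_{-i}=-y_i$ and $y_1>\dots>y_{m'}>0$. Put $t_s=\log(y_s^2/y_{s+1}^2)>0$ for $1\leq s<m'$. The numbers $\lambda_i-(2m-4i+1)$, for $1\leq i\leq m'$, have sum zero. Up to a constant, the restriction is
\begin{equation}\label{concave}
4\sum_{1\leq i<j\leq m'}\log\bigl(1-e^{-(t_i+\dots+t_{j-1})}\bigr)-\sum_{s=1}^{m'-1}D_st_s,\qquad
D_s=\sum_{i=1}^s\bigl(\lambda_i-(2m-4i+1)\bigr).
\end{equation}
For $s\leq B$ we have $D_s>0$, because $\lambda\geq2m$. For $s>B$ we have $D_s=\sum_{i=s+1}^{m'}(2m-4i+1)>0$. So \eqref{concave} tends to $-\infty$ when some $t_s$ tends to $0$ or $\infty$, and it attains a maximum. Its Hessian in the variables $t_s$ is negative definite.

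The involution $(y_i)\mapsto(-y_{-i})$ preserves $\Psi$. Hence this maximum is a critical point $y$ of the unrestricted function. We normalize it by $y_1=1$.

\subsection{The outer points are close together}
\begin{lemma}\label{width}
$1-y_B<\tau/2$.
\end{lemma}
\begin{proof}
Let $J=\{j\mid|y_j|<y_B\}$ and $G(z)=\sum_{j\in J}1/(z-y_j)$. We first show that
\begin{equation}\label{Gbound}
G(z)\leq\frac{m}{\sqrt{z^2-y_B^2}}+\frac1{z-y_B}\qquad\text{for }z>y_B.
\end{equation}
For $j\in J$ we have $\lambda_j=0$, and the critical point equation reads
$$\sum_{l\in J,\,l\neq j}\frac1{y_j-y_l}=\sum_{i=1}^B\frac{2y_j}{y_i^2-y_j^2}.$$
The right side has the sign of $y_j$. So does $\psi(y_j)$, where
$$\psi(x)=\frac{x(y_B^2-x^2)}{z^2-x^2}=x-\frac{z^2-y_B^2}{2}\Bigl(\frac1{z-x}-\frac1{z+x}\Bigr).$$
Multiply the equation by $2\psi(y_j)$ and sum over $J$. Since the points $y_j$, $j\in J$, are symmetric about $0$, we get
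$$0\leq\sum_{\substack{j,l\in J\\ j\neq l}}\frac{\psi(y_j)-\psi(y_l)}{y_j-y_l}
=|J|(|J|-1)-(z^2-y_B^2)\Bigl(G(z)^2-\sum_{j\in J}\frac1{(z-y_j)^2}\Bigr).$$
The last sum is at most $G(z)/(z-y_B)$. Hence $G^2-G/(z-y_B)\leq m^2/(z^2-y_B^2)$, which implies \eqref{Gbound}.

Next we compare $y_1,\dots,y_B$ with the Hermite zeros $h_1>\dots>h_B$. Put $\sigma=4\sqrt{2B}/\lambda$, and choose $i\in\{1,\dots,B\}$ maximizing $y_i-\sigma h_i$. Then $y_i-y_j\geq\sigma(h_i-h_j)$ for $1\leq j\leq B$, and the two sides have the same sign. By \eqref{hermite} and \eqref{lambda},
$$\sum_{\substack{1\leq j\leq B\\ j\neq i}}\frac1{y_i-y_j}\leq\frac{h_i}\sigma\leq\frac\lambda4,\qquad
1-y_i\leq\sigma(h_1-h_i)\leq\frac{16B}\lambda\leq64\tau^2.$$
In particular $\frac12\leq y_i\leq 1$. The critical point equation at $y_i$ gives
$$\frac\lambda2\leq\frac{\lambda_i}{2y_i}=\sum_{\substack{1\leq j\leq B\\ j\neq i}}\frac1{y_i-y_j}+\sum_{j=1}^B\frac1{y_i+y_j}+G(y_i)\leq\frac\lambda4+2B+G(y_i).$$
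Suppose that $y_i-y_B\geq\tau/4$. Then $y_i^2-y_B^2\geq\tau/8$, and \eqref{Gbound} gives $\lambda/4\leq2B+m\sqrt{8/\tau}+4/\tau$. Multiplying by $\tau/m$, we get
$$\frac1{16}\leq2\tau^2+\sqrt{8\tau}+\frac4m<0.03,$$
which is false. Therefore $1-y_B<64\tau^2+\tau/4<\tau/2$.
\end{proof}

\subsection{The Hessian}
\begin{lemma}\label{hessian}
The Hessian of $\Psi$ at $y$ has rank $m-1$.
\end{lemma}
\begin{proof}
Put $\Lambda_i=\lambda_i/y_i^2$ if $\mu_i>0$, and $\Lambda_i=0$ otherwise. The negative of the Hessian is the quadratic form
$$H(v)=\sum_{i<j}\frac{2(v_i-v_j)^2}{(y_i-y_j)^2}-\sum_i\Lambda_iv_i^2,$$
where $i,j$ run over all $m$ indices. By symmetry, the odd vectors ($v_{-i}=-v_i$) are $H$-orthogonal to the even vectors ($v_{-i}=v_i$). The odd vectors are the tangent vectors to the symmetric configurations. By Section \ref{symmetric}, the kernel of $H$ on them is spanned by $y$.

Let $v$ be a real even vector in the kernel. Pairing it with the constant vector gives $\sum_{i=1}^B\Lambda_iv_i=0$. Hence
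\begin{equation}\label{variance}
\sum_{i=1}^B\Lambda_iv_i^2=\sum_{1\leq i<j\leq B}\frac{\Lambda_i\Lambda_j}{\Lambda_1+\dots+\Lambda_B}(v_i-v_j)^2,
\end{equation}
and similarly for the indices $-1,\dots,-B$. Lemma \ref{width} gives $\lambda\leq\Lambda_i\leq3\lambda$ for $1\leq i\leq B$. So for $1\leq i<j\leq B$,
$$\frac{\Lambda_i\Lambda_j}{\Lambda_1+\dots+\Lambda_B}\leq\frac{9\lambda}B<\frac3{\tau^2},\qquad\frac2{(y_i-y_j)^2}>\frac8{\tau^2}.$$
Substituting \eqref{variance}, we see that $H(v)$ is a combination of all the $(v_i-v_j)^2$ with positive coefficients. As $H(v)=0$, the vector $v$ is constant. Then $\sum\Lambda_iv_i=0$ forces $v=0$.
\end{proof}

\subsection{Proof of Proposition \ref{fourends}}
By Lemmas \ref{hessian} and \ref{single}, each of the $\binom{B}{B/2}$ choices of $\mu$ gives a non-degenerate balanced configuration for small $\delta$. The neck sizes are the same for all choices.

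Suppose that two of these configurations lie in the same $\mathfrak{S}$-orbit for a sequence $\delta\to0$. The affine maps relating them fix $0$, and the moduli of their ratios tend to $1$, since $y_1=1$ for both. In the limit, a rotation identifies the two divisors $\sum_{i=1}^B\mu_i([y_i]+[-y_i])$ formed by the second levels. Ordering the points by modulus shows that the two choices of $\mu$ agree. \qed

\section{Proof of Theorem \ref{many}}

\subsection{Embeddedness}
\begin{lemma}\label{embedded}
Let $L\geq3$, $n_1=1$, $n_k\geq k$ for all $k$, and $n_L>L$. Then $\vn$ is admissible, and $Q_1(c)<\dots<Q_r(c)$ on a non-empty open subset of $\mathcal{C}(\vn)$.
\end{lemma}
\begin{proof}
The inequalities say that the sequence $A_0,\dots,A_r$ is strictly concave. This defines an open convex cone in $\R_{>0}^L$. Its closure contains the sequences given by $A_k=k$ and by $A_k=L+1-k$, for $1\leq k\leq L$. By \eqref{dirichlet}, the value of $W$ at the first is $\sum_k(k-k^2/n_k)>0$. Its value at the second is at most $\frac12(L^2+L)-L^2<0$. So $W$ changes sign along a segment in the open cone, and has a simple zero there. The other conditions for admissibility are clear.
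\end{proof}

\subsection{The choice of type}\label{choice}
We claim that for large $g$ there is a type as in Lemma \ref{embedded}, with $N-L=g$, for which $d\Phi$ generically has at least $g^{-A}\rho_r^g$ orbits of simple zeros. Here $A$ denotes a constant depending only on $r$.

If $r=4$, take $(1,3B,m)$ with $B=2\lfloor g/30000\rfloor$ and $m=g+2-3B$. Then $m\geq10^4B$. The claim follows from Proposition \ref{fourends}, Lemma \ref{spread}, and the bound $\binom{B}{B/2}\geq2^B/(B+1)$.

If $r\geq5$, take $\vn=(1,2,n_3,\dots,n_L)$. By Theorem \ref{count}(b), the number of orbits is at least
\begin{equation}\label{orbits}
\frac{\nu(\vn)}{\prod_kn_k!}=\frac12\prod_{k=3}^{L-1}\binom{n_k+n_{k+1}-2}{n_{k+1}}.
\end{equation}
Put $s=r-3$ and $\theta=\pi/(r-1)$. For $0\leq j\leq s+1$, let $x_j=C\sin(j\theta)\sin((j+1)\theta)$, with $C$ chosen so that $\sum x_j=1$. Then $x_0=x_{s+1}=0$, the other $x_j$ are positive, and
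$$x_{j-1}+x_j=2C\cos\theta\,\sin^2(j\theta).$$
Choose $n_{j+2}=gx_j+O(1)$ for $1\leq j\leq s$, with $N-L=g$. For large $g$, Lemma \ref{embedded} applies. By Stirling's formula, the logarithm of \eqref{orbits} is
$$g\sum_{j=1}^sx_j\log\frac{(x_{j-1}+x_j)(x_j+x_{j+1})}{x_j^2}+O(\log g)=g\log(4\cos^2\theta)+O(\log g).$$
This proves the claim.

\subsection{Distinct surfaces with equal growths}\label{equal}
Fix this type. By Lemmas \ref{quadric} and \ref{embedded}, there is $c^0\in\mathcal{C}(\vn)$ with $Q_1(c^0)<\dots<Q_r(c^0)$ at which there are $K\geq g^{-A}\rho_r^g$ orbits of simple zeros. Allowing for complex conjugation, we can choose at least $K/2$ configurations $p^\alpha$, no two of which are related by a relabelling and a similarity of the plane. Theorem \ref{gluing} gives embedded surfaces $M^\alpha(t,c)$ of genus $g$. They are defined for $0<t\leq t_0$ and for $c$ in a closed coordinate ball $D\subset\mathcal{C}(\vn)$ centred at $c^0$.

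If $t_0$ and $D$ are small, no surface of one family is congruent to a surface of another. Indeed, a congruence preserves the vertical direction, which is normal to the ends. So it preserves the waists of the necks, along which the tangent plane is vertical. It cannot reverse the order of the levels, because $n_1\neq n_L$. Hence it induces a similarity between the horizontal positions of the necks, level by level. If this happened for arbitrarily small $t_0$ and $D$, two of the $p^\alpha$ would be related in the excluded way.

It remains to match the growths. The linear map $c\mapsto Q(c)$ identifies $\R^L$ with the space of growth vectors, whose entries have sum zero. Under this identification, the growths of $M^\alpha$ define a continuous map
$$q^\alpha:[0,t_0]\times D\to\R^L,\qquad q^\alpha(0,c)=c.$$
Since $dW(c^0)\neq0$, there are local coordinates $(\varpi,W)$ on $\R^L$ centred at $c^0$, with $\varpi$ taking values in $\R^{L-1}$. We may take $D$ to be a ball in the coordinate $\varpi$. For small $t_0$, the map $\varpi\circ q^\alpha$ has no zero on $[0,t_0]\times\partial D$. At $t=0$ its only zero is $c^0$, which has degree one. By the Leray--Schauder continuation principle, its zero set contains a connected set $T^\alpha$ joining $(0,c^0)$ to $\{t_0\}\times D$.

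The image of $T^\alpha$ under $W\circ q^\alpha$ is an interval containing $0$. So at least one of the following holds on the part of $T^\alpha$ where $t>0$:
\begin{itemize}
\item $W\circ q^\alpha$ takes every sufficiently small positive value;
\item it takes every sufficiently small negative value;
\item it takes the value $0$.
\end{itemize}
One of these alternatives is shared by at least a third of the $\alpha$. The corresponding families contain surfaces with the same values of $\varpi$ and $W$, and hence with the same growths. Therefore $\mathcal{N}(g,r)\geq K/6$, and Theorem \ref{many} follows after increasing $A$. \qed

\subsection{The growth rate}
Apply the computation of Section \ref{choice} to the types $(1,n_2,\dots,n_L)$, now with $s=r-2$. It shows that $\nu(\vn)/\prod n_k!$ can grow like $(4\cos^2(\pi/r))^g$. This is a count with multiplicity, and Theorem \ref{count}(b) does not cover these types.

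\begin{question}
Are most balanced configurations of these types non-degenerate for generic neck sizes? If so, Theorem \ref{many} would hold with $\rho_r=4\cos^2(\pi/r)$ for all $r\geq4$.
\end{question}

\end{document}
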